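\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{The minimal volume of irregular threefolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth irregular complex $3$-fold of general type has canonical volume at least $\frac45$. A family of Godeaux surfaces over an elliptic curve attains this value.
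\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over the complex numbers.

\subsection{Background}
By theorems of Hacon--McKernan, Takayama and Tsuji, the canonical volumes of smooth projective varieties of general type of a given dimension are bounded away from zero. The exact minimum is known in few cases. For surfaces it is $1$, and for irregular surfaces it is $2$ \cite{Bo}. In dimension three, Bie, Du and Yu recently showed that it is $\frac1{420}$ in general \cite{BDY1} and $\frac1{30}$ when $p_g>0$ \cite{BDY2}. The irregular case has remained open.

\begin{ques}
What is the smallest canonical volume of an irregular $3$-fold of general type?
\end{ques}

J.~Chen and M.~Chen \cite{CC} obtained the lower bound $\frac1{22}$. Jiang \cite{Ji}, who denotes this minimum by $\epsilon_I(3)$, improved the bound to $\frac38$, and to our knowledge this is the best result so far. The sharp inequality $\vol(X)\ge\frac43\chi(\omega_X)$ of Hu and Zhang \cite{HZ1} gives no information when $\chi(\omega_X)\le0$.

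\subsection{Main results}
We show that $\epsilon_I(3)=\frac45$.

\begin{theorem}\label{main1}
Every smooth projective irregular $3$-fold $X$ of general type satisfies
$$\vol(X)\ge\frac45.$$
\end{theorem}

\begin{theorem}\label{main2}
Over every elliptic curve there is a fibration in Godeaux surfaces whose total space $X$ has ample canonical divisor, a single singular point, of type $\frac15(1,2,3)$, and $K_X^3=\frac45$.
\end{theorem}

We do not classify the $3$-folds attaining the minimum.

\subsection{Sketch of the proof}
Known results reduce Theorem \ref{main1} to a fibration $f:X\to B$ over an elliptic curve, with general fibre $F$. Suppose that the volume is less than $\frac45$.

\textbf{Case 1}: $(K_F^2,p_g(F))\ne(1,1)$. We estimate the volume by the slopes of $f_*\CO_X(mK_X)$, as in \cite{CH,CC,Ji}. As in \cite{HZ2}, these slopes make $K_X-aF$ nef, and nefness in turn bounds the slopes. The estimates force $P_2(X)=1$, and Reid's formula then leaves few baskets. We exclude them by intersection theory, using Miyaoka's inequality when $(K_F^2,p_g(F))=(1,2)$.

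\textbf{Case 2}: $K_F^2=p_g(F)=1$. Two types of basket survive the numerical tests. Here $\deg f_*\omega_X=0$, so the fibres have constant periods. This does not make $f$ isotrivial, because Torelli fails for these surfaces \cite{Ca,Us}. We use a twisted $2$-form to build a derivation of degree one of the relative canonical algebra. (A related derivation of degree two, on regular $3$-folds, is used in \cite{Yu,BDY2}.) The resulting differential equations for the two sextics defining $F$ contradict the degrees of certain bundles on $B$.

\subsection{Notation and conventions}
A minimal $3$-fold has $\mathbb Q$-factorial terminal singularities and nef canonical divisor. A \emph{$(k,p)$-surface} is a minimal surface of general type with $K^2=k$ and $p_g=p$. Projective bundles parametrize quotients. Pullbacks to resolutions are suppressed. The slope of a bundle on a cover of $B$ is always divided by the degree of the cover.

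\section{Preliminaries}

In Sections 2--5, $X$ is a minimal $3$-fold of general type and $f:X\to B$ is a fibration over an elliptic curve, with general fibre $F$. We write
$$K=K_X,\qquad k=K_F^2,\qquad \CE_m=f_*\CO_X(mK),\qquad P_m=h^0(X,mK).$$

\subsection{Surfaces}
We use the following facts about a minimal surface $S$ of general type.
\begin{itemize}
\item[(S1)] $K_S^2\ge2p_g-4$. If $q>0$, then $p_g>0$ and $K_S^2\ge2\chi(\CO_S)$ \cite{Bo}.
\item[(S2)] $|2K_S|$ is free if $p_g>0$ or $K_S^2\ge5$ (Francia, Reider, Catanese--Ciliberto; see \cite{Ci}), and $|3K_S|$ is free if $K_S^2\ge2$ \cite{Rd}.
\item[(S3)] If $p_g=0$ and $K_S^2\ge2$, the bicanonical map is generically finite \cite{Xi}.
\item[(S4)] The canonical model of a $(1,2)$-surface is a hypersurface of degree $10$ in $\PP(1,1,2,5)$ \cite{Ho}. That of a $(1,1)$-surface is an intersection of two sextics in $\PP(1,2,2,3,3)$ \cite{Ca}.
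\end{itemize}

\subsection{Slopes and nefness}
An indecomposable bundle on $B$ is semistable, and it is stable if its rank and degree are coprime \cite{At}. A bundle is ample exactly when its indecomposable summands have positive degree. In particular an ample bundle of rank $r$ has minimal slope $\mu_{\min}\ge1/r$.

Let $\nu$ (resp.\ $\tau$) be the largest $a$ such that $K-aF$ is nef (resp.\ pseudo-effective). For a nonzero subbundle $\CW\subseteq\CE_m$, resolve the map $X\dashrightarrow\PP(\CW)$ and write
$$mK=M_\CW+N_\CW.$$
Here $M_\CW$ is the pullback of the tautological class and $N_\CW\ge0$ is the fixed $\mathbb Q$-divisor. The class $M_\CW-\mu_{\min}(\CW)F$ is nef \cite[Corollary 3.5]{Mi}. For $\CW=\CE_2$ we write simply $M$ and $N$.

Parts (2) and (3) below are variants of \cite[Lemma 2.4 and Corollary 2.10]{HZ2}.

\begin{lemma}\label{slopes}
\begin{enumerate}
\item $\tau\ge\mu_{\max}(\CE_m)/m$.
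\item If the systems $|mK_F|$, $m\in I$, have no common base point, then $\nu\ge\min_{m\in I}\mu_{\min}(\CE_m)/m$.
\item If $a\in\mathbb Q$ and $K-aF$ is nef and big, then $\mu_{\min}(\CE_m)>(m-1)a$ for $m\ge2$. In particular $\CE_m$ is ample of degree $P_m$.
\item $K^3\ge k(\tau+2\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take for $\CW$ the part of maximal slope. For (2), a vertical curve has nonnegative degree on $K$, and a horizontal curve lifts to a curve outside $N_{\CE_m}$ for some $m\in I$. For (3), an \'etale base change makes $a$ integral. Kawamata--Viehweg vanishing then gives $H^1(B,\CE_m\otimes A^{-1})=0$ for all line bundles $A$ of degree $(m-1)a$. Finally, (4) is the inequality $(K-\tau F)(K-\nu F)^2\ge0$.
\end{proof}

\begin{lemma}\label{newgen}
Suppose that $k=1$, $|2K_F|$ is free and $M^3=4$. Let $t$ be a local parameter at $p\in B$, and suppose that the image $Y\subseteq\PP(\CE_2)$ of $X$ has integral fibre $Y_p$. If a local section $s$ of $\Sym^3\CE_2$ is nonzero on $Y_p$ and its image in $\CE_6$ is divisible by $t^2$, then $K^3\ge\frac56$.
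\end{lemma}

\begin{proof}
The divisor $N$ is vertical. A component $G$ of $f^*p$ with $M^2G>0$ dominates $Y_p$, so $3\,\mathrm{ord}_GN\ge2\,\mathrm{ord}_Gf^*p$. Hence $M^2N\ge\frac23M^2F=\frac83$, and $8K^3\ge M^3+M^2N\ge\frac{20}3$.
\end{proof}

\subsection{Plurigenera}
Suppose that $q(F)=0$. Then $R^1f_*\omega_X=0$ and $\chi(\omega_X)=\deg\CE_1$ by \cite{Ko}. By Fujita's decomposition \cite{CD}, $\CE_1$ is the direct sum of an ample bundle and line bundles of degree zero. Reid's formula \cite{Re} reads, for $m\ge2$,
$$P_m=\frac{m(m-1)(2m-1)}{12}K^3+(2m-1)\deg\CE_1+\sum_{(b,r)}\sum_{j=1}^{m-1}\frac{\overline{jb}\,(r-\overline{jb})}{2r}.$$
The sum runs over the basket, and the bar denotes the residue modulo $r$. We abbreviate $(1,r)$ to $r$.

\begin{lemma}\label{baskets}
Suppose that $q(F)=0$, $P_2=1$ and $K^3<\frac45$. Then $\deg\CE_1=0$ and $K^3\le\frac34$, with equality only for the basket $\{2,4\}$. If $K^3\ge\frac12$, the basket appears in the following table.
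$$\begin{array}{l|c|cccc}
\text{basket}&K^3&P_3&P_4&P_5&P_6\\\hline
\{2,2,2\}&1/2&2&5&9&16\\
\{2,4\}&3/4&3&7&13&23\\
\{2,r\},\ r\ge5&1/2+1/r&3&7&13&22\\
\{3,3\}&2/3&3&6&12&21\\
\{3,4\},\{3,5\},\{3,6\},\{4,4\},\{(2,7)\}&\le7/12&3&6&\le11&
\end{array}$$
\end{lemma}

\begin{proof}
The case $m=2$ gives $\deg\CE_1=0$ and $K^3=2-\sum b(r-b)/r$. Each term of the sum is at least $\frac12$, and at least $\frac65$ if $b\ge2$. The table lists the baskets whose sum lies in $(\frac65,\frac32]$.
\end{proof}

\begin{lemma}\label{reduction}
Suppose that $K^3<\frac45$. Then $q(F)=0$. If $p_g(F)=0$, then $k\le4$. If $p_g(F)>0$ and $F$ is not a $(1,2)$-surface, then $P_2=1$.
\end{lemma}

\begin{proof}
By (S1) and (S2) we may assume that $|2K_F|$ is free. The rank of $\CE_2$ is $\rho=k+\chi(\CO_F)$, and Lemma \ref{slopes} gives
\begin{equation}\label{basic}
K^3\ge\frac k2\bigl(\mu_{\max}(\CE_2)+2\mu_{\min}(\CE_2)\bigr)\ge\frac{3k}{2\rho}.
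\end{equation}
This is at least $1$ if $q(F)>0$, or if $p_g(F)=0$ and $k\ge5$.

For the last assertion, (S1) gives $\rho\le3k$. Suppose that $P_2\ge2$. If $\mu_{\min}(\CE_2)\ge2/\rho$, then $K^3\ge1$. Otherwise a summand of minimal slope has degree one and rank $s<\rho$, so
$$K^3\ge\frac k2\Bigl(\frac1{\rho-s}+\frac2s\Bigr)\ge\frac{(1+\sqrt2)^2}6>\frac45.\qedhere$$
\end{proof}

\section{Fibres with $K_F^2\ge2$}

\begin{theorem}\label{k2}
If $k\ge2$, then $K^3\ge\frac45$.
\end{theorem}

We assume that $K^3<\frac45$ and derive a contradiction.

\subsection{The case when $p_g(F)>0$}
By Lemmas \ref{reduction} and \ref{baskets}, $K^3\le\frac34$ and $\CE_1$ contains a line bundle $\CL$ of degree zero. It defines an effective Weil divisor $D\equiv K$ on the canonical model. Let $D_h$ be the strict transform of its horizontal part.

The quotient of $\CE_2$ by the saturation of $\CL\CE_1$ is ample of rank $k+1$, and the components of $D_h$ map into its projectivization. So $M-\frac1{k+1}F$ is nef on them, and
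$$M^2D_h\ge\frac2{k+1}MFD_h=\frac{4k}{k+1}>2.$$
Since $M^2D_h$ is an integer,
$$3\ge4K^3=(2K)^2D\ge(2K)^2D_h\ge M^2D_h\ge3.$$
Thus $K^3=\frac34$ and $D$ has no vertical component.

Let $S$ be a component of $D_h$. As $N$ is vertical, $N|_S$ is effective, and the equalities above give $KNS=MNS=0$. Hence $N^2S=0$, and the Hodge index theorem gives $N|_S=0$. But $N$ contains the preimage of every point where $2K$ is not Cartier. So $2K$ is Cartier along $D$, and it is clearly Cartier outside $D$. This contradicts the basket being $\{2,4\}$.

\subsection{The case when $p_g(F)=0$}
Here $k\le4$, and $\CE_2$, $\CE_3$ have ranks $k+1$, $3k+1$. By (S2), $\nu\ge1/(9k+3)$.

Let $0\le n\le\nu$ and $n\le a\le\frac12\mu_{\min}(\CE_2)$. The classes $A=K-nF$ and $A'=\frac12M-aF$ are nef, and $A-A'-(a-n)F$ is effective. Intersecting it with $A^2+AA'+A'^2$ gives
$$K^3\ge3kn+(a-n)s,\qquad s=k+\tfrac12KMF+\tfrac14M^2F.$$
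By (S3), $M|_F$ defines a generically finite map to $\PP^k$. Since $F$ is not ruled, $M^2F\ge2k-2$. The Hodge index theorem gives $(KMF)^2\ge k\,M^2F$.

If $k=4$, then $s\ge8$, and $(a,n)=(\frac1{10},0)$ gives $K^3\ge\frac45$. If $k=3$, then $s\ge6$, and $(a,n)=(\frac18,\frac1{30})$ gives $K^3\ge\frac{17}{20}$.

Let $k=2$. If $KMF=2$, then $M|_F\equiv K_F$ by the Hodge index theorem. The canonical model of $F$ is then a double plane branched along an octic, contrary to $p_g(F)=0$. Hence $KMF\ge3$ and $s\ge4$. If $P_2\ge2$, we may take $(a,n)=(\frac14,0)$, and $K^3\ge1$. If $P_2=1$, then $(a,n)=(\frac16,\frac1{21})$ gives $K^3\ge\frac{16}{21}>\frac34$, contrary to Lemma \ref{baskets}. This proves Theorem \ref{k2}.

\section{Fibres with $K_F^2=1$: Part I}

\begin{theorem}\label{k1a}
If $F$ is a $(1,0)$-surface or a $(1,2)$-surface, then $K^3\ge\frac45$.
\end{theorem}

Again we assume that $K^3<\frac45$.

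\subsection{The case when $p_g(F)=0$}
Put $R_m=H^0(F,mK_F)$. For $m=2,3,4,6$ its dimension is $2,4,7,16$.

We first recall why the pencil $|2K_F|$ has no fixed curve on the canonical model of $F$. Otherwise its movable part has degree one on $K_F$. By parity and the Hodge index theorem it has the form $K_F+\sigma$, with $\sigma$ a nontrivial torsion class. Then $h^1(K_F+\sigma)=1$, so $F$ has an irregular \'etale cover with $K^2=\chi$, contrary to (S1).

The base scheme $\Gamma$ is therefore a complete intersection of length four. By the Koszul complex, the kernel of $R_m\to H^0(\Gamma,mK_F)$ is $R_2R_{m-2}$. For $m=3$ this map is thus bijective. Consequently $|2K_F|$ and $|3K_F|$ have no common base point, and
\begin{equation}\label{R6}
R_6=R_2R_4+R_3R_3.
\end{equation}

Put $a=\frac12\mu_{\min}(\CE_2)$ and $\gamma=(K-aF)(K-\nu F)$. We claim that $\gamma S\ge0$ for every prime divisor $S$ on a resolution. If $S\not\subset N$, then $K-aF$ is pseudo-effective on $S$. If $S$ is vertical, then $\gamma S=K^2S$. If $S\subset N$ is horizontal, it is contracted on the canonical model of $X$, so $\gamma S=0$. The claim follows, and $\gamma(K-\tau F)\ge0$ reads
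\begin{equation}\label{god}
K^3\ge\tau+a+\nu.
\end{equation}

If $P_2\ge2$, then $\tau\ge a\ge\frac12$ and $K^3\ge1$. So $P_2=1$, $a=\frac14$ and $\nu>0$. Hence $\frac12<K^3\le\frac34$, and $\CE_3$ has rank $4$ and degree $3$. There are four possibilities for its extreme slopes.

If they are $(2,\frac13)$, then \eqref{god} gives $K^3\ge\frac23+\frac14$. If they are $(1,\frac23)$, it gives $K^3\ge\frac13+\frac14+\frac29$. Both exceed $\frac34$.

If they are $(1,\frac12)$, the part $\CW$ of slope $1$ has rank two, and $\nu\ge\frac16$. The class $A=\frac13(M_\CW-F)$ is nef and $KAF>0$. Therefore
$$\gamma(K-\tfrac13F)\ge\gamma A=(K-\tfrac13F)(K-\nu F)A+\tfrac1{12}KAF>0.$$
This says that $K^3>\frac13+\frac14+\nu\ge\frac34$, a contradiction.

Finally, suppose that $\CE_3$ is stable. Then $\nu\ge\frac14$, so Lemma \ref{slopes}(4) forces $K^3=\frac34$ and $\tau=\frac14$. Since $P_4=7$, the bundle $\CE_4$ is semistable of slope $1$. By \eqref{R6}, $\mu_{\min}(\CE_6)\ge\frac32$. So $P_6\ge24$, whereas Lemma \ref{baskets} gives $P_6=23$.

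\subsection{The case when $p_g(F)=2$}
Let $\mathcal A$ be the saturation of $\Sym^2\CE_1$ in $\CE_2$. Then $\deg\mathcal A\ge0$, and $\CL=\CE_2/\mathcal A$ is an ample line bundle. By (S4), $X$ maps with degree two onto a bundle of quadric cones $Q\subset\PP(\CE_2)$.

The equation of $Q$ spans a line subbundle of $\Sym^2\mathcal A$, say of degree $d$. Its discriminant is nonzero, so $3d\le2\deg\mathcal A$. Hence
$$K^3\ge\tfrac18M^3=\tfrac14(2\deg\CE_2-d)\ge\tfrac13\deg\mathcal A+\tfrac12\deg\CL.$$
It follows that $\deg\mathcal A=0$ and $\deg\CL=1$. So $P_2=1$, $\CE_2$ is stable, and $\mathcal A=\Sym^2\CE_1$. Moreover $M^3=4$, and every fibre of $Q$ is $\PP(1,1,2)$.

The subsheaf $\CE_1\CE_2\subseteq\CE_3$ has full rank and degree two. If it were proper, a local section that is nonzero on a fibre of $Q$ would be divisible by $t$ in $\CE_3$, and Lemma \ref{newgen} would apply to its square. Thus $\CE_3=\CE_1\CE_2$ and $P_3=2$. The basket is therefore $\{2,2,2\}$, with $K^3=\frac12$. By \cite{Re},
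$$Kc_2(X)=24\chi(\omega_X)+\sum(r-1/r)=\tfrac92.$$

By Miyaoka's theorem \cite[Theorem 1.1]{Mi}, the class $3c_2-K^2$ of a minimal $3$-fold is nonnegative on nef divisors. Since $c_2(F)=35$,
$$0\le(3c_2(X)-K^2)(K-\nu F)=13-104\nu.$$
With Lemma \ref{slopes}(2) this gives $\nu=\frac18$. The class $K-\frac18F$ is big, so Lemma \ref{slopes}(3) yields
\begin{equation}\label{E3}
\mu_{\min}(\CE_3)>\tfrac14.
\end{equation}

By \cite{At}, $\PP(\CE_2)\cong\Sym^4B$. The effective divisors numerically equivalent to the tautological class $H$ are the divisors $H_\alpha$ of cycles containing a point $\alpha\in B$. The class $4H-F$ is proportional to the pullback of an ample class under the map $\Sym^4B\to\PP^3/B[4]$, which contracts the translation orbits. If $Q$ contained no orbit, $4H-F$ would be ample on $Q$ and we would have $\nu>\frac18$. So $Q$ contains the image of a map
$$g:B\to\Sym^4B,\qquad b\mapsto\textstyle\sum_i[p_i+b].$$

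Write $\CE_1=\CL_0\oplus\CL_1$, with local generators $x_0,x_1$. The sections $x_0^2$, $x_0x_1$, $x_1^2$ define $H_{\alpha-e}$, $H_\alpha$, $H_{\alpha+e}$ for some $\alpha,e\in B$. The equation of $Q$ shows that the multiplicity function $n$ of $g^*H_\alpha=\sum[\alpha-p_i]$ satisfies
$$2n(b)=n(b+e)+n(b-e).$$
Being bounded, $n$ is invariant under translation by $e$. So the three pullbacks coincide, and $x_1/x_0$ has no zero or pole along $g$.

Evaluation along $g$ therefore maps the pullback of $\CE_3=\CE_1\CE_2$ onto $g^*(\CL_0\otimes\CO(H))$, which has degree $4$. Since $g$ has degree $16$ over the base, this contradicts \eqref{E3}. Theorem \ref{k1a} is proved.

\section{Fibres with $K_F^2=1$: Part II}

\begin{theorem}\label{k1b}
If $F$ is a $(1,1)$-surface, then $K^3\ge\frac45$.
\end{theorem}

Assume that $K^3<\frac45$. Then $P_2=1$ and $\deg\CE_1=0$, and $K^3\ge\frac12$ by \eqref{basic}.

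\subsection{General settings}
Let $\KK=\mathbb C(B)$. By (S4), the canonical ring of the geometric generic fibre is
$$\overline\KK[x,y_1,y_2,z_1,z_2]/(g_1,g_2).$$
Put $u_0=x^2$, and let $U=\langle u_0,y_1,y_2\rangle$ be the part of degree two. A bar denotes reduction modulo $x$.

Since $|2K_F|$ is free, the quadratic parts of $g_1,g_2$ in $z$ have no common zero. Their pencil thus contains exactly two squares, and completing these gives Catanese's normal form \cite{Ca}:
\begin{equation}\label{normal}
g_1=z_1^2+2xz_2\ell_1+c_1,\qquad g_2=z_2^2+2xz_1\ell_2+c_2,
\end{equation}
with $\ell_i\in U$ and $c_i\in\Sym^3U$. It is unique up to scaling and exchanging the indices. The binary cubics $\bar c_1,\bar c_2$ are coprime, because $K_F$ is Cartier.

The bundle $\CE_2$ is stable of slope $\frac13$. Hence $\CY=\CE_2/\CE_1^2$ is a stable bundle of rank two and degree one. The subsheaf $\CE_1\CE_2\subset\CE_3$ is saturated: if $xu$ were divisible by $t$ for a nonvanishing local section $u$ of $\CE_2$, Lemma \ref{newgen} would apply to $x^2u^2$. So $\CZ=\CE_3/\CE_1\CE_2$ is an ample bundle of rank two and degree $P_3-1\le2$. In particular it is semistable.

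The relations have degree six, so $\CE_1,\dots,\CE_5$ embed in the polynomial ring. Inside that ring, let $\CS^0$ be the $\CO_B$-algebra generated by $\CE_1,\CE_2,\CE_3$, and let $\CS$ be generated by $\CE_1,\dots,\CE_4$. Locally $\CS^0$ is a polynomial algebra. Filtering by powers of $x$ gives
\begin{equation}\label{degrees}
(\deg\CS^0_4,\deg\CS^0_5,\deg\CS^0_6)=
\begin{cases}(5,9,18),&P_3=2,\\(6,12,24),&P_3=3.\end{cases}
\end{equation}
The relation bundle $\CR=\ker(\CS_6\to\CE_6)$ has rank two, and $\deg\CR\ge\deg\CS_6-P_6$. Reduction modulo $x$ gives an injection $\CR\to\Sym^2\CZ$ and a rational injection $\CR\dashrightarrow\Sym^3\CY$. The latter is regular wherever $\CS=\CS^0$.

\begin{lemma}\label{structure}
One of the following holds.
\begin{itemize}
\item[(I)] $\CS=\CS^0$, and $\CR$ is a stable subbundle of $\Sym^3\CY$ of degree three.
\item[(II)] $\CS=\CS^0$ outside one point $p$. Near $p$, one adjoins $w\in\CE_4$ with $tw\in\CS^0_4$. On an \'etale cover $B'\to B$ of degree at most two,
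$$\CZ=\CZ_1\oplus\CZ_2,\qquad\CR\cong\CZ_1^2\oplus\CZ_2^2,$$
where the $\CZ_i=\langle\bar z_i\rangle$ have slope one.
\end{itemize}
In both cases $\CS_m=\CE_m$ for $m\le5$, the element $x$ is a nonzerodivisor on every fibre of $\CS$, and $(\ell_1,\ell_2)\ne(0,0)$.
\end{lemma}

\begin{proof}
Suppose first that $\deg\CR\ge2\deg\CZ$. Then $\CR$ is a subbundle of $\Sym^2\CZ$ of the same slope. The quotient defines a quadratic form on $\CZ$, whose discriminant is a nonzero section of a line bundle of degree zero. So its isotropic lines $\langle\bar z_i\rangle$ never meet. On an \'etale cover of degree at most two, they split $\CZ$ and $\CR$ as in (II), with $\CZ_i$ of the same slope as $\CZ$.

If $P_3=2$, then $\CS=\CS^0$ and $\deg\CR\ge2$, so this applies. Completing the squares introduces no poles. Thus $\ell_i$ is a map to $\CE_2$ from a line bundle of slope $\frac12$, and must vanish. The $c_i$ then give an injection $\CR\to\Sym^3\CE_2$ over $B$, between bundles of slope one. Now $\Sym^2\CZ$ is a sum of three distinct line bundles differing by $2$-torsion, and $\CR$ is the sum of two of them. But $\Sym^3\CE_2$ is a sum of line bundles differing by $3$-torsion, because $\PP(\CE_2)$ is flat with holonomy $(\mathbb Z/3)^2$. This is a contradiction.

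So $P_3=3$ and $P_5\ge12$, and the basket is $\{3,3\}$ or $\{2,r\}$. For $\{3,3\}$, \eqref{degrees} gives $\CS^0_m=\CE_m$ for $m\le5$ and $\deg\CR\ge3$. Since $\Sym^3\CY$ is semistable of slope $\frac32$, we get (I).

For $\{2,r\}$, the quotient $\CE_4/\CS_4^0$ has length one, which gives $p$ and $w$. Then $\deg\CS_5=13=P_5$ and $\deg\CS_6=27$, so $\deg\CR\ge4$. The first paragraph gives (II). If $tw$ were divisible by $x$ in the fibre of $\CS^0$ at $p$, the map $\CR\to\Sym^3\CY$ would be regular, which the slopes forbid. Hence $x$ is a nonzerodivisor on the fibre of $\CS$.

Finally, if $\ell_1=\ell_2=0$, the involution $z\mapsto-z$ is defined over $\KK$, and $\CE_1\CE_2$ is a direct summand of $\CE_3$ of slope $\frac13$. But $K-\frac16F$ is nef, and it is big because $K^3>\frac12$. This contradicts Lemma \ref{slopes}(3).
\end{proof}

\subsection{A derivation of degree one}
Let $X'$ be a resolution of $X$, let $dt$ be a nonzero $1$-form on $B$, and let $\partial$ be the dual vector field. By Leray, $H^1(X',\omega_{X'}\otimes f^*\CE_1^{-1})\ne0$. Hard Lefschetz with unitary coefficients gives a nonzero section $\Omega$ of $\Omega^2_{X'}\otimes f^*\CE_1^{-1}$. Since $q(F)=0$, we have $dt\wedge\Omega\ne0$. So locally on $B$, the form $\Omega$ is an ordinary $2$-form and $x=dt\wedge\Omega$ generates $\CE_1$.

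Over a small affine open subset of $B$ there is an operator $\nabla:\omega_{X'}\to\omega_{X'}^2$ with
$$\nabla(hs)=h\nabla s+(dh\wedge\Omega)s.$$
Indeed, such operators form a torsor under $\omega_{X'}$, and $R^1f_*\omega_{X'}=0$. It extends to a derivation of $\bigoplus\CE_m$ of degree one, with $\nabla h=x\,\partial h$ for $h\in\CO_B$. The operator $x^{-1}\nabla$ is well defined up to a regular multiple of the Euler derivation.

By Lemma \ref{structure}, $\nabla$ lifts to $\CS$ and $\nabla\CR\subseteq x\CR$. So $x^{-1}\nabla$ defines a holomorphic connection on $\PP(\CR)$. We call a relation $g$ over $\overline\KK$ \emph{horizontal} if $\nabla g\in\langle xg\rangle$.

Put $y=\nabla x$. Then $\bar y\ne0$. Otherwise $x^{-1}\nabla$ would give a global holomorphic connection on $\CR\otimes\CE_1^{-6}$, whose degree is $3$ or $4$.

For $h\in\overline\KK[U]$ we can write
$$\nabla h=z_1\partial_ah+z_2\partial_bh+xh'.$$
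Here $a,b\in U^*$ annihilate $u_0$, and $h\mapsto h'$ is a derivation of degree zero extending $\partial$, with $u_0'=2y$. Also $\nabla z_i\in\Sym^2U+x\langle z_1,z_2\rangle$. Write
$$\nabla g_1=x(\alpha_1g_1+\beta_1g_2),\qquad\nabla g_2=x(\beta_2g_1+\alpha_2g_2).$$
In the first identity, compare the coefficients of $xz_2^2$, of $z_2$ and of $x$ over $\overline\KK[U]$. This gives
\begin{gather}
\beta_1=2\ell_1(b),\label{e1}\\
\partial_bc_1+2y\ell_1+2u_0\ell_1'\in\langle u_0\ell_1\rangle,\label{e2}\\
c_1'\equiv\alpha_1c_1+\beta_1c_2\pmod{\ell_1}.\label{e3}
\end{gather}
Symmetric identities hold for $g_2$.

\begin{lemma}\label{ode}
Suppose that $\beta_1=0$, $\ell_1\ne0$ and $\bar y^2\nmid\bar c_1$. Then $\bar\ell_1\ne0$, $b\ne0$, $\bar c_1(b)=0$ and $\ell_1'\in\langle\ell_1\rangle$.
\end{lemma}

\begin{proof}
Suppose that $\ell_1=\kappa u_0$. By \eqref{e2}, $\partial_bc_1\equiv-6\kappa u_0y$ modulo $u_0^2$. So $b\ne0$ and $c_1=v^3+u_0d$, where $v(b)=0$ and $d(b)=-3\kappa y(b)$. The hypothesis on $\bar c_1$ gives $y(b)\ne0$. Evaluating \eqref{e3} at $b$ gives $2y(b)d(b)=0$, a contradiction.

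So $\bar\ell_1\ne0$, and $\partial_b\bar c_1=-2\bar y\bar\ell_1$ shows that $b\ne0$ and $\bar c_1(b)=0$. Again $y(b)\ne0$, since otherwise $\bar y$ is proportional to $\bar\ell_1$ and $\bar y^2\mid\bar c_1$. Take a basis $u_0,\ell_1,v$ of $U$ with $v(b)=1$, and write
$$c_1=\ell_1d+e(u_0,v).$$
Then $d(b)=-y(b)$, and \eqref{e2} gives $2u_0\ell_1'\equiv-\partial_ve$ modulo $\ell_1$.

Suppose that $e\ne0$, and let $\epsilon u_0^jv^{3-j}$ be its term of lowest order in $u_0$. Then $j\ge1$. By \eqref{e3}, $\ell_1'd+e'\equiv\alpha_1e$ modulo $\ell_1$. The coefficient of $u_0^{j-1}$ gives
$$\Bigl(\frac{3-j}2+2j\Bigr)\epsilon\,y(b)=0,$$
which is impossible. Hence $e=0$ and $\ell_1'\in\langle\ell_1\rangle$.
\end{proof}

\subsection{A family of plane cubics}
For $\lambda\ne0,\infty$ we have $g_1+\lambda g_2=Z_1^2+\lambda Z_2^2+C_\lambda$, where
$$Z_1=z_1+\lambda x\ell_2,\qquad Z_2=z_2+\lambda^{-1}x\ell_1,\qquad C_\lambda=c_1+\lambda c_2-u_0(\lambda^2\ell_2^2+\lambda^{-1}\ell_1^2).$$
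Treat $\lambda$ as a variable, and set $\partial\lambda=-\beta_1+(\alpha_1-\alpha_2)\lambda+\beta_2\lambda^2$. Then $\nabla$ multiplies $g_1+\lambda g_2$ by $x(\alpha_1+\lambda\beta_2)$. Reducing modulo $Z_1,Z_2$ gives
\begin{equation}\label{lax}
\Delta C_\lambda=(\alpha_1+\lambda\beta_2)C_\lambda,\qquad\Delta h=h'-\lambda\ell_2\partial_ah-\lambda^{-1}\ell_1\partial_bh.
\end{equation}
This also holds for each $\lambda\in\overline\KK^*$ such that $g_1+\lambda g_2$ is horizontal.

The family $G_\lambda=\lambda C_\lambda$ is cubic in $\lambda$. Let $S$, $T$, $\mathrm{disc}$ be the invariants of ternary cubics of degrees $4$, $6$, $12$. Suitably normalized, $S$ and $T$ are the Weierstrass coefficients of the Jacobian \cite{AKM}.

Suppose that a member $G_{\lambda_0}$ is divisible by the square of a linear form $v$. Put
\begin{equation}\label{limit}
\lambda-\lambda_0=s^2,\qquad v=sv^*,\qquad G^*=G/s^2.
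\end{equation}
Then $G^*$ is regular at $s=0$. Hence an invariant of $G$ of degree $d$ vanishes at $\lambda_0$ to order at least $d/2$. This applies at $\lambda=0$ and $\lambda=\infty$. So $\mathfrak D=\lambda^6\,\mathrm{disc}(C_\lambda)$ is a binary form of degree $24$. It is the discriminant of the quadratic twist $J$, by $\lambda$, of the Jacobian of $C_\lambda$.

\begin{lemma}\label{K3}
The form $\mathfrak D$ is nonzero and has at least three distinct roots. The relations corresponding to its roots are horizontal.
\end{lemma}

\begin{proof}
Identify $\overline\KK$ with $\mathbb C$, and work in the chart $\mathbb A^4=\{x=1\}$. Let $\mathcal V\subset\mathbb A^4\times\PP^1$ be the total space of the pencil $g_1+\lambda g_2$. We compute the coefficient of $\xi^3\eta$ in its Hodge--Deligne polynomial $E(\mathcal V;\xi,\eta)$ in two ways.

Projecting to $\mathbb A^4$ gives $E(\mathcal V)=E(\mathbb A^4)+\xi\eta\,E(\{g_1=g_2=0\})$. So the coefficient is $p_g(F)=1$.

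The fibres over $0$ and $\infty$ contribute nothing to it. Indeed, $\{g_1=0\}$ is an affine space bundle over $\{\ell_1\ne0\}$. The rest is $\mathbb A^1\times\{\ell_1=z_1^2+c_1=0\}$, and the second factor is at most a curve or an affine cubic surface.

The remaining part of $\mathcal V$ is a family of affine conics over $\mathbb A^2\times\mathbb G_m$, degenerating over $\Sigma=\{C_\lambda=0\}$. Let $\widetilde\Sigma$ be the double cover of $\Sigma$ given by $\sqrt{-\lambda}$. Complete the smooth conics, and split the singular ones into two lines. This shows that the contribution is $\xi\eta(E(\widetilde\Sigma)-E(\Sigma))$ plus a polynomial in $\xi\eta$. Hence $p_g(\widetilde\Sigma)-p_g(\Sigma)=1$, where $p_g$ is summed over components.

The general $C_\lambda$ is therefore smooth, since otherwise all components would be ruled. A genus one fibration has the same $p_g$ as its Jacobian, so $p_g(J)=1$. An elliptic surface over $\PP^1$ with at most two singular fibres has constant $j$-invariant and Euler number at most $20$, hence $p_g=0$. This proves the first assertion.

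Write $\Delta=\partial+A$, with $A$ a linear vector field. By \eqref{e1}, $\mathrm{tr}A\equiv-\beta_1/(2\lambda)$ modulo $\overline\KK[\lambda]$. By \eqref{lax},
$$\partial\log\mathrm{disc}(C_\lambda)=12(\alpha_1+\lambda\beta_2-\mathrm{tr}A).$$
Its polar part $6\beta_1/\lambda$ cancels that of $\partial\log\lambda^6$. Hence $\partial\mathfrak D\in\overline\KK[\lambda]\mathfrak D$, and each linear factor of $\mathfrak D$ generates a $\partial$-stable ideal. So the finite roots are horizontal. A root at infinity is treated symmetrically.
\end{proof}

\subsection{Case (II)}
\begin{prop}\label{II}
Case \textup{(II)} does not occur.
\end{prop}

\begin{proof}
\textbf{Step 1}. We show that $\beta_1=\beta_2=0$. They define holomorphic maps between $\CZ_1^2$ and $\CZ_2^2$, which have the same degree. If one is nonzero, then $\PP(\CR)=\PP^1\times B'$, with connection $\partial+\theta$ for a nonzero vector field $\theta$ on $\PP^1$. A horizontal multisection either lies over a zero of $\theta$ or avoids these zeros. In the second case its projection to $\PP^1$ is constant, which is absurd. So there are at most two horizontal relations, contrary to Lemma \ref{K3}.

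\textbf{Step 2}. We compute at a point over $p$. Lift local generators of $\CZ_i$ to $\tilde z_i\in\CE_3$. Then
$$tw=q+x(\zeta_1\tilde z_1+\zeta_2\tilde z_2),\qquad g_i=\tilde z_i^2+2wm_i+r_i.$$
Here $q\in\Sym^2\CE_2$, $m_i\in\CE_2$, and $r_i\in\CS^0_6$ has degree at most one in $\tilde z$. Completing the squares gives, up to regular terms,
\begin{equation}\label{poles}
z_i=\tilde z_i+\zeta_ixm_i/t,\qquad\ell_1=\zeta_2m_1/t,\qquad\ell_2=\zeta_1m_2/t.
\end{equation}

Write $\nabla\tilde z_i\equiv\sigma_iw$ modulo $\CS^0_4$. In $\CS[w^{-1}]$ consider the ideal $\mathfrak m=(x,y_1,y_2,\tilde z_1,\tilde z_2)$, and note that $t\in\mathfrak m^2$. Apply $\nabla$ to the equation for $tw$, and take the coefficient of $xw$ modulo $\mathfrak m^2$. At $t=0$ we get
\begin{equation}\label{rho}
\rho_1+\rho_2=1,\qquad\rho_i:=\zeta_i\sigma_i.
\end{equation}
Also $\nabla g_i\in x\CR\subset\mathfrak m^2$. The coefficient of $w\tilde z_i$ gives $m_1(a)=-\sigma_1$ and $m_2(b)=-\sigma_2$ at $t=0$.

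\textbf{Step 3}. We may assume that $\ell_1\ne0$. We show that the mean of $\rho_1$ over the points above $p$ is $\frac23$.

By \eqref{poles}, $\ell_1$ maps the line bundle $\CL=\CZ_1^2\otimes\CZ_2^{-1}\otimes\CE_1^{-1}(-p)$, of slope zero, to $\CE_2$. This map has no zero, because $\frac12>\frac13$. In particular $\zeta_2m_1\ne0$ over $p$.

The cubic $\bar c_1$ has at most simple poles over $p$, so it spans a line subbundle of $\Sym^3\CY$ of slope at least $1$. The line subbundle spanned by $\bar y$ is defined over $B$, so it has slope at most $0$. A cubic divisible by $\bar y^2$ therefore spans a line subbundle of slope at most $\frac12$. Thus Lemma \ref{ode} applies, and a local generator $e$ of $\CL$ satisfies
$$\nabla e=e(a)z_1+nxe.$$

The function $n$ is regular away from $p$. Over $p$, take $e=t\ell_1$. The regularity of $\nabla e$ and \eqref{poles} show that $n$ has a simple pole with residue $-\zeta_1m_1(a)=\rho_1$. Since $\beta_1=0$, the summand $\CZ_1^2$ of $\CR$ is preserved by $x^{-1}\nabla$. On $\CL^3\otimes\CZ_1^{-2}$ the Euler ambiguity cancels, so we obtain a global logarithmic connection with residues $3\rho_1$. This line bundle has slope $-2$, and the residue theorem gives the claim.

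\textbf{Step 4}. If $\ell_2\ne0$, the mean of $\rho_2$ is also $\frac23$, contrary to \eqref{rho}. If $\ell_2=0$, then $\zeta_1m_2=0$ at each point over $p$. So $\rho_1=0$ or $\rho_2=0$ there, and $\rho_1\in\{0,1\}$. As there are at most two such points, the mean is not $\frac23$.
\end{proof}

\subsection{Case (I)}
After pullback by multiplication by two on $B$, the bundle $\CY$ becomes a sum of two copies of a line bundle \cite{At}. The subbundle $\CR\subset\Sym^3\CY$ has the same slope as $\Sym^3\CY$, so it becomes constant. Thus the pencil $\bar c_1+\lambda\bar c_2$ defines a constant map $\phi:\PP(\CY)\to\PP(\CR)$ of degree three.

Since $\CR$ is stable, $\PP(\CR)$ has only one holomorphic connection. So the horizontal relations are exactly the constant ones. Since $\CY$ and $\CR$ have odd degree, no constant point of either projective bundle is defined over $\KK$. In particular $\bar y$ is not constant.

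\begin{lemma}\label{branch}
We have $\bar\ell_1,\bar\ell_2\ne0$, and $0,\infty$ are not branch points of $\phi$. Either $\phi$ has two branch points, where $C_\lambda$ is a cube, or it has four, where $C_\lambda$ is the product of a line and a double line.
\end{lemma}

\begin{proof}
Suppose that $\beta_1=0$. Then $\langle g_1\rangle$ is constant, hence not defined over $\KK$, hence conjugate to $\langle g_2\rangle$. So both $\ell_i$ are nonzero. Since $\bar c_1$ is constant, Lemma \ref{ode} applies and shows that $b$ is a constant point. Then $\partial_b\bar c_1=-2\bar y\bar\ell_1$ makes $\bar y$ constant, a contradiction. So $\beta_1\ne0$, and likewise $\beta_2\ne0$. The first assertion follows from \eqref{e1} and the horizontality of the branch points.

The ramification type $(3,2,2)$ would single out a constant point defined over $\KK$. So the type is $(3,3)$ or $(2,2,2,2)$.

Let $P\in\{u_0=0\}$ be a ramification point of index $e$ over $\lambda$. As $P$ is constant, $\Delta u_0=2y$ does not vanish at $P$. Let $s$ be a local equation of $\{u_0=0\}$, and rescale $\Delta$ so that $\Delta s=1$. The map
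$$h\mapsto\sum_n(-s)^n\Delta^nh/n!$$
is a ring endomorphism of the completed local ring of the plane at $P$. It kills $s$, and by \eqref{lax} it multiplies $C_\lambda$ by a unit. Modulo $s$, the cubic $C_\lambda$ is a unit times an $e$-th power. Hence it is so in the completed local ring, and $C_\lambda$ has a component of multiplicity $e$.
\end{proof}

\begin{prop}\label{I}
Case \textup{(I)} does not occur.
\end{prop}

\begin{proof}
\textbf{Two branch points}. The corresponding horizontal relations are
$$q_1(Z)+v_1^3\qquad\text{and}\qquad q_2(W)+v_2^3.$$
Here $Z,W$ are the two pairs $(Z_1,Z_2)$, the $q_i$ are nondegenerate, and $u_0,v_1,v_2$ is a basis of $U$. Write $\bar y=\kappa_1\bar v_1+\kappa_2\bar v_2$. Then $\kappa_1\kappa_2\ne0$, since $\bar y$ is not constant.

Apply $\nabla$ to these relations and take the parts even in $x$. This gives
$$\nabla Z_i\in\langle v_1^2,xZ_1,xZ_2\rangle,\qquad\nabla W_i\in\langle v_2^2,xW_1,xW_2\rangle.$$
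Write $W-Z=x(n_0u_0+n_1v_1+n_2v_2)$, with vectors $n_i\in\overline\KK^2$. Apply $\nabla$, and take the coefficient of $v_1v_2$ modulo $x$. We get $\kappa_1n_2+\kappa_2n_1=0$. So
$$W-Z\equiv xn(\kappa_1v_1-\kappa_2v_2)\pmod{x^3}$$
for a vector $n$, which is nonzero because $\bar\ell_i\ne0$.

Choose a linear form $\zeta\ne0$ with $\zeta(n)=0$. Then $\zeta(W)-\zeta(Z)=\kappa x^3$ for some $\kappa$. Apply $\nabla$ again. The terms of order zero and one in $x$ show that $\nabla\zeta(Z)=x\psi(Z)$ and $\nabla\zeta(W)=x\psi(W)$ for a single linear form $\psi$. The terms of order two give
$$\psi(n)(\kappa_1\bar v_1-\kappa_2\bar v_2)=3\kappa(\kappa_1\bar v_1+\kappa_2\bar v_2).$$
Hence $\kappa=\psi(n)=0$, and $\psi$ is proportional to $\zeta$.

The line $\langle\zeta(Z)\rangle=\langle Z_1,Z_2\rangle\cap\langle W_1,W_2\rangle$ is Galois invariant. So it defines a line subbundle $\CL\subset\CE_3$ with $\nabla\CL\subseteq x\CL$. Then $\CL^4\otimes(\det\CR)^{-1}$ carries a global holomorphic connection. Therefore $4\deg\CL=3$, which is impossible.

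\textbf{Four branch points}. Let $\Pi$ be the sextic form vanishing at the four branch points and at $0,\infty$. At these six points $G_\lambda$ is divisible by a square. By \eqref{limit} and a degree count, $S(G)$, $T(G)$, $\mathrm{disc}(G)$ are constant multiples of $\Pi^2$, $\Pi^3$, $\Pi^6$, and the last is nonzero by Lemma \ref{K3}. So all other members are smooth, the six limits $G^*|_{s=0}$ are smooth, and the Jacobian is the twist by $\Pi$ of a fixed elliptic curve $A$.

Let $P_1,P_2,P_3$ be the points of $C_\lambda\cap\{u_0=0\}$. The point $P_1$ parametrizes the line $\PP^1=\{u_0=0\}$. The other two are exchanged over the quadratic extension given by the discriminant of $\bar c_1+\lambda\bar c_2$, which is $\Pi/\lambda$ up to a constant. Hence $\delta=P_2-P_3$ is a point, over the function field of this line, of the twist of $A$ by $\lambda$. In other words, $\delta$ is an odd morphism $D\to A$, where $D\to\PP^1$ is the double cover branched at the six roots of $\bar c_1\bar c_2$.

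We determine the zeros of $\delta$. Away from the roots of $\Pi$, the $P_i$ are distinct. At a branch point, write $G=v_1v_2^2$. The limit cubic meets $\{u_0=0\}$ in $v_1((v_2^*)^2+\kappa v_1^2)=0$, where $\kappa\ne0$ because $\bar c_1,\bar c_2$ are coprime. So the $P_i$ remain distinct there.

At $\lambda=0$, use coordinates $u_0,\ell_1,v$. The limit cubic is $-u_0(\ell_1^*)^2+c_1(u_0,0,v)$, and its smoothness implies that $\bar\ell_1\nmid\bar c_1$. The $P_i$ all tend to $(0:1:0)$. The local coordinate $v/\ell_1^*$ takes on them the values $r_is+O(s^2)$, where the $r_i$ are the distinct roots of $\bar c_1(1,r)$. The same holds at $\lambda=\infty$. Thus $\delta$ vanishes exactly at the six ramification points of $D\to\PP^1$, and it vanishes simply there.

It follows that $\wp\circ\delta$ is a rational function on $\PP^1$ of degree six. Let $e_1,e_2,e_3$ be the finite branch values of $\wp$. The zeros of $\wp\circ\delta-e_i$ have even order, as $D\to\PP^1$ is unramified at them. So $(\wp-e_1)/(\wp-e_3)$ and $(\wp-e_2)/(\wp-e_3)$ pull back to squares on $\PP^1$. Their square roots generate an extension of $\overline\KK(\wp)$ of degree four. Hence $4$ divides $6$, a contradiction.
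\end{proof}

\subsection{Proof of Theorem \ref{k1b}}
By Propositions \ref{II} and \ref{I}, neither alternative of Lemma \ref{structure} occurs. So the assumption $K^3<\frac45$ is false.

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{main1}}
Replace $X$ by a minimal model. If its Albanese dimension is at least two, then $K_X^3\ge2$ by \cite[Theorem 1.4 and Proposition 4.3]{Ji}. Otherwise let $f:X\to B$ be the Albanese fibration. If $g(B)\ge2$, the nefness of $K_{X/B}$ \cite[Theorem 1.4]{Oh} gives $K_X^3\ge6(g(B)-1)K_F^2\ge6$. If $g(B)=1$, then either $K_F^2\ge2$, or $K_F^2=1$ and $p_g(F)\le2$. Theorems \ref{k2}, \ref{k1a} and \ref{k1b} cover these cases.

\subsection{Proof of Theorem \ref{main2}}
We twist Godeaux's classical construction. Write $B=B'/\langle e\rangle$, where $B'$ is an elliptic curve and $e\in B'$ has order four. For $i\in\mathbb Z/4$ put $p_i=ie$, and let $A=\sum p_i$. Consider
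$$P=\PP\Bigl(\bigoplus_i\CO_{B'}(p_i)\Bigr),$$
with tautological class $H$ and coordinates $x_i\in H^0(H-p_i)$.

Since $5p_i-A\sim p_{i+2}$, there are sections $a_i$ of $\CO_{B'}(5p_i-A)$ with a single simple zero, at $p_{i+2}$. We choose them to be translates of $a_0$, and set
$$Y=\Bigl\{\sum a_ix_i^5=0\Bigr\}\in|5H-A|.$$
The $a_i$ have distinct simple zeros, so $Y$ is smooth. Adjunction gives $K_Y=H|_Y$, which is ample, and $K_Y^3=5\cdot4-4=16$.

Let $\mu_5$ act on $x_i$ with weight $2^i$. Translation by $e$ permutes the $x_i$ and the $a_i$ cyclically, and it normalizes $\mu_5$. So $G=\mu_5\rtimes\mathbb Z/4$ acts on $Y$. The elements outside $\mu_5$ act freely, as they do so on $B'$.

The fixed locus of $\mu_5$ on $P$ consists of the four coordinate sections. Each meets $Y$ in one point, and these four points form a single orbit. At the one where $x_0\ne0$, the functions $x_j/x_0$ for $j=1,2,3$ are local coordinates on $Y$, with weights $1,3,2$.

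Hence $X=Y/G$ has exactly one singular point, which is terminal of type $\frac15(1,2,3)$. Its canonical divisor is ample, and
$$K_X^3=\frac{16}{20}=\frac45.$$
It maps onto $B$, and the general fibre is the Godeaux quotient of the Fermat quintic. A resolution of $X$ therefore attains equality in Theorem \ref{main1}.

\end{document}
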